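\documentclass[12pt]{article}
\usepackage{geometry,amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\DeclareMathOperator{\capacity}{cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}

\title{The size of the set of Valiron deficient values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which subsets of the plane can consist of Valiron deficient values of a single meromorphic function. The answer is the same for entire functions. Zero capacity is necessary but not sufficient, and the class of such sets is not even closed under finite unions.

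We also show that the estimate $m(r,a)=o(\psi(T(r)))$ holds outside a set of zero capacity for all meromorphic functions precisely when $\int^\infty \psi(t)^{-2}dt<\infty$. In particular, the classical exponent $1/2$ is sharp. These results answer both parts of Problem 1.2 in Hayman's list.
\end{abstract}

\section{Introduction}

Let $f$ be a non-constant meromorphic function in the plane, with proximity function $m(r,a)$, counting function $N(r,a)$ and characteristic $T(r)$. By the first main theorem, $m(r,a)+N(r,a)=T(r)+O(1)$. The {\em Valiron deficiency} of a value $a$ is
$$
\Delta(a,f)=\limsup_{r\to\infty}\frac{m(r,a)}{T(r)},
$$
and we write $V(f)=\{a\in\C:\Delta(a,f)>0\}$. A classical theorem going back to Ahlfors and Nevanlinna \cite[Chapter X]{nevanlinna} states that
\begin{equation}
\label{eq:classical}
m(r,a)=O\bigl(T(r)^{1/2+\eps}\bigr)
\end{equation}
for all $a$ outside a polar set, that is, a set of zero logarithmic capacity. Hence $V(f)$ is polar.

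Problem 1.2 in Hayman's list \cite{hayman-list}, which dates from 1967, asks how large $V(f)$ can be and whether (\ref{eq:classical}) can be sharpened. Hyllengren \cite{hyllengren} treated the first question for finite order. He proved that the values in a set $E$ can all have deficiency at least some $\delta>0$ exactly when, for some $\lambda>1$, the set $E$ is covered infinitely often by a sequence of discs of radii $\exp(-\lambda^j)$. For infinite order, Hayman \cite{hayman72} showed that every polar $F_\sigma$ set is contained in $V(f)$ for some entire $f$. This leaves a gap between polar $F_\sigma$ sets and general polar sets. On the second question, we know of no earlier result.

In this paper, we answer both questions. By an {\em $\eps$-set}, we mean a non-empty finite union of closed discs of radius $\eps$. A {\em Hyllengren set} is a set of the form $\limsup_j B(a_j,\exp(-2^j))$. A {\em tower set} is a set of the form $\limsup_k K_k$, where $K_k$ is an $\eps_k$-set, $\eps_1<1$, and
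\begin{equation}
\label{eq:tower}
\capacity K_{k+1}\le \exp(-1/\eps_k),\qquad k\ge1.
\end{equation}
Thus the capacity allowed in one generation is dictated by the finest scale of the previous one.

\begin{theorem}
\label{main-thm}
For a set $E\subset\C$, the following are equivalent:

{\em (i)} $E\subset V(f)$ for some non-constant meromorphic function $f$ in the plane.

{\em (ii)} $E\subset V(f)$ for some non-constant entire function $f$.

{\em (iii)} $E$ can be covered by countably many Hyllengren sets and one tower set.
\end{theorem}

A polar $F_\sigma$ set always lies in a tower set: write it as an increasing union of compact sets, and cover the $k$-th one by sufficiently small discs. For $G_\delta$ sets, the situation is different.

\begin{corollary}
\label{liouville}
Let $E$ be the set of real $x$ such that, for infinitely many $n$, one has $|x-p2^{-n}|<\exp(-4^n)$ with some integer $0\le p\le 2^n$. Then $E$ is a polar $G_\delta$ set which is not contained in $V(f)$ for any meromorphic function $f$ in the plane. However, $E\subset V(f_1)\cup V(f_2)$ for two entire functions $f_1,f_2$.
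\end{corollary}

Our second theorem replaces (\ref{eq:classical}) by an exact integral test. Its first half follows from the classical argument, and the new part is the second half.

\begin{theorem}
\label{error-thm}
Let $\psi:[1,\infty)\to[1,\infty)$ be non-decreasing, with $\psi(t)/t$ non-increasing.

{\em (i)} If $\int_1^\infty\psi(t)^{-2}dt<\infty$, then every non-constant meromorphic function satisfies $m(r,a)=o(\psi(T(r)))$ for all $a$ outside a polar set.

{\em (ii)} If $\int_1^\infty\psi(t)^{-2}dt=\infty$, then there exist an entire function and a compact set $F$ of positive capacity such that
$$
\limsup_{r\to\infty}\frac{m(r,a)}{\psi(T(r))}=\infty,\qquad\text{for every }a\in F.
$$
\end{theorem}

For example, (\ref{eq:classical}) cannot be improved to $O(\sqrt{T(r)\log T(r)})$.

Our constructions are loosely inspired by an idea of Ivrii \cite{ivrii}. He answered two other questions from Hayman's list with a lacunary series whose values on successive circles shadow a planar Brownian motion, up to an error too small to affect which values the path avoids. We also use blocks of high-frequency terms, some of which follow covering maps that omit a prescribed $\eps$-set. The new issue in the plane is the cost of such a block. We show that degree $\eps^{-C}$ is enough. A block of degree $D$ can push the characteristic up to about $D$ by the time the radius doubles, and this is the origin of (\ref{eq:tower}). A form of the second main theorem shows that the cost cannot be avoided.

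\begin{remark}
(i) Approximating the law of a stopped motion by the boundary distribution of a holomorphic function is a known technique, see Bu and Schachermayer \cite{bu-schachermayer}, Poletsky \cite{poletsky} and Sundberg \cite{sundberg}. Here we need bounds on the degree as well. The use of covering maps to produce deficient values goes back to Frostman.

(ii) Like Hyllengren's theorem, Theorem \ref{main-thm} describes the subsets of the sets $V(f)$. We do not prescribe $V(f)$ exactly, nor the values of the deficiencies.
\end{remark}

\subsection{Notation}

We write $B(a,r)$ for a closed disc and $\D$ for the open unit disc. The limsup of a sequence of sets consists of the points lying in infinitely many of them. We denote by $\PP_r$ and $\E_r$ the normalized length and the mean on $\{|z|=r\}$, so that $m(r,a)=\E_r\log^+(1/|f-a|)$. For a compact set $K$ and a measure $\mu$, put
$$
\tau(K)=\log\frac1{\capacity K},\qquad U_\mu(x)=\int\log|x-y|\,d\mu(y),\qquad I(\mu)=-\int U_\mu\,d\mu.
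$$
For a tower set, we write $L_k=\log(1/\eps_k)$. Since $K_{k+1}$ contains a disc of radius $\eps_{k+1}$,
\begin{equation}
\label{eq:tower2}
L_{k+1}\ge\tau(K_{k+1})\ge e^{L_k}.
\end{equation}

\section{Background in potential theory}

Let $K$ be an $\eps$-set with equilibrium measure $\omega$. The Green function $G_K=U_\omega+\tau(K)$ is non-negative, vanishes on $K$ and is harmonic off $K$. Comparison with any one of the discs $B(c,\eps)\subset K$ gives
\begin{equation}
\label{eq:green}
G_K(x)\le\log^+(|x-c|/\eps).
\end{equation}
We use two more standard facts \cite[Theorems 5.1.4 and 5.3.2]{ransford}. On Borel subsets of a set of diameter at most $d$, the quantity $1/\log(d/\capacity)$ is countably subadditive. A compact subset of the real line has length at most four times its capacity.

The first lemma allows us to coarsen an $\eps$-set.

\begin{lemma}
\label{thickening}
Let $K\subset B(0,R)$ be an $\eps$-set, where $\eps<1\le R$. For $0<\beta<1$, let $K'$ be the union of the concentric discs of radius $2\eps^\beta$. Then
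$\tau(K')\ge\beta\tau(K)-\log 6R$.
\end{lemma}

\begin{proof}
Let $B(c,\eps)$ be one of the discs of $K$. Averaging $U_\omega$ over its boundary, we get
$\int\log\max(|c-y|,\eps)\,d\omega(y)=-\tau(K)$. For $x\in B(c,2\eps^\beta)$ and $y\in K$,
$$
|x-y|\le3\max(|c-y|,\eps^\beta)\le 6R\,\max(|c-y|,\eps)^\beta.
$$
Hence $U_\omega\le-\beta\tau(K)+\log6R$ on $K'$. If $\omega'$ is the equilibrium measure of $K'$, then $-\tau(K')\le\int U_{\omega'}d\omega=\int U_\omega\,d\omega'$, and the lemma follows.
\end{proof}

The second lemma moves a measure onto many small circles at little cost in energy. Redistributions of this kind appear in the work of Kleptsyn and Quintino \cite{kleptsyn-quintino}.

\begin{lemma}
\label{redistribution}
Let $\mu$ be a probability measure of finite energy on $B(0,1/2)$. Let $\tau_1,\dots,\tau_n\ge1$ and $S=\sum1/\tau_i$. There exist points $a_i\in\supp\mu$ and a probability measure $\nu$ on the circles $|x-a_i|=e^{-\tau_i}/2$ such that $I(\nu)\le I(\mu)+2/S$.
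\end{lemma}

\begin{proof}
Choose the $a_i$ independently with law $\mu$. Let $\sigma_i$ be the uniform probability measure on the $i$-th circle and $\nu=\sum\sigma_i/(S\tau_i)$. We have $I(\sigma_i)\le2\tau_i$. For $i\ne j$, the mutual energy of $\sigma_i$ and $\sigma_j$ is at most $\log(1/|a_i-a_j|)$, whose expectation is $I(\mu)\ge0$. So the expectation of $I(\nu)$ is at most $I(\mu)+\sum2\tau_i/(S\tau_i)^2=I(\mu)+2/S$.
\end{proof}

\section{Building blocks}

We call $(g,r,t,D)$ a {\em state} if $t\ge10$ is an integer, $D\ge t$, and $g$ is a polynomial of degree at most $D$ with $|g|\le e^t$ on $B(0,r)$. Put
$$
r'=re^{t/D}.
$$
The maximum principle at infinity gives $|g(z)|\le e^t(|z|/r)^D$ for $|z|\ge r$. In particular, $|g|\le e^{2t}$ on $B(0,r')$.

A polynomial $h$ is a {\em successor} of the state if $|h|\le e^{55t}$ on $B(0,r')$ and $h-g$ vanishes to order at least $60D$ at the origin. By the Schwarz lemma, a successor satisfies
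\begin{equation}
\label{eq:successor}
|h(z)-g(z)|\le2e^{55t}(|z|/r')^{60D}\le e^{-t}(|z|/r)^D,\qquad |z|\le r.
\end{equation}

\subsection{Approaching a sequence of points}

The first block is cheap: it multiplies the degree by a constant. It relies on the convergence of Bernstein polynomials near an interval where the data are constant, an observation of Kantorovich, see \cite[Chapter 4]{lorentz}.

\begin{lemma}
\label{cheap-block}
There are constants $c_s>0$, $s=1,2,\dots$, with the following property. Given a state and points $a_s\in B(0,t)$, there exist a successor $h$ of degree at most $300D$ and radii $\rho_s\in[r,r']$ such that
$$
\PP_{\rho_s}\bigl(|h-a_s|\le e^{-c_st}\bigr)\ge c_s,
$$
whenever $t$ exceeds a threshold depending only on $s$.
\end{lemma}

\begin{proof}
Let $n=48t$ and $b_i(\zeta)=\binom ni\zeta^i(1-\zeta)^{n-i}$. We first show that for $x\in[0,1]$ and $0<d\le1$,
\begin{equation}
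\label{eq:tail}
\sum_{|i/n-x|\ge d}|b_i(\zeta)|\le2e^{-nd^2},\qquad\text{if }|\zeta-x|\le d^2/16.
\end{equation}
Put $u=|\zeta|+|1-\zeta|$ and $x'=|\zeta|/u$. Then $1\le u\le1+d^2/8$, $|x'-x|\le d/16$ and $|b_i(\zeta)|=u^nb_i(x')$. By Hoeffding's inequality for the binomial distribution, the sum is at most $2\exp\bigl(nd^2/8-2n(15d/16)^2\bigr)$, which gives (\ref{eq:tail}).

Let $I_s=[1-2^{-s},1-2^{-s-1})$, with midpoint $x_s$ and half-length $d_s$. Set $N=\lceil5D/t\rceil$, $\zeta=(z/r')^N$ and
$$
h(z)=g(z)\sum_{i/n<1/4}b_i(\zeta)+\sum_{s\ge1}a_s\sum_{i/n\in I_s}b_i(\zeta).
$$
The degree of $h$ is at most $D+nN\le300D$. On $B(0,r')$, we have $|h|\le e^{2t}3^n\le e^{55t}$. As $\sum b_i=1$, the difference $h-g$ vanishes to order at least $nN/4\ge60D$. Thus $h$ is a successor.

Let $\rho_s=r'x_s^{1/N}\in[r,r']$. On a part of the circle $|z|=\rho_s$ of measure at least $d_s^2/(16\pi)$, we have $|\zeta-x_s|\le d_s^2/16$. There we apply (\ref{eq:tail}) with $d=1/4$ to the terms containing $g$, and with $d=d_s$ to the rest. This yields
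$$
|h-a_s|\le4e^{2t-n/16}+4te^{-nd_s^2}=4e^{-t}+4te^{-48d_s^2t}.
$$
We may therefore take $c_s=d_s^2/64$.
\end{proof}

\subsection{Stopping on a set of small capacity}

For the rest of this section, $t\ge10$ and $K\subset B(0,t)$ is an $\eps$-set with $\tau(K)\ge40t$. We write $\eps=e^{-L}$, so that $L\ge40t$, and put
$$
R=e^{8t},\qquad\rho=1-e^{-8L}.
$$
By conformal invariance, the values of a covering map on a circle are distributed like Brownian motion at a stopping time. The next lemma shows that the circle of radius $\rho$ is already close enough to the boundary for the motion to feel $K$.

\begin{lemma}
\label{covering}
If $e^{2t}\le|w|\le3e^{2t}$, then there is a holomorphic function $\varphi$ on $\D$ with $\varphi(0)=w$ and $|\varphi|<R$ such that for every $a\in K$,
$$
\min_{|\zeta|=\rho}|\varphi(\zeta)-a|\ge\frac{e^{-9L}}3\qquad\text{and}\qquad\E_\rho\log^+\frac1{|\varphi-a|}\ge t.
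$$
\end{lemma}

\begin{proof}
Let $\Omega$ be the component of $\{|x|<R\}\setminus K$ containing $w$, and let $\varphi:\D\to\Omega$ be a universal covering map with $\varphi(0)=w$. Write $d(\zeta)=\dist(\varphi(\zeta),\partial\Omega)$.

\medskip

{\em Step 1.} A holomorphic map $F:\D\to\D$ with $|F(0)|\le1/2$ satisfies $1-|F(\zeta)|\ge(1-|\zeta|)/3$. We apply this to $\varphi/R$, and to $\eps/(\varphi-c)$ for each disc $B(c,\eps)$ of $K$. It follows that $d(\zeta)\ge\eps(1-|\zeta|)/3$, which is the first assertion.

\medskip

{\em Step 2.} The Schwarz--Pick lemma for a branch of $\varphi^{-1}$ gives $d(\zeta)\le(1-|\zeta|^2)|\varphi'(\zeta)|$. Since $\varphi'$ has no zeros, $\E_\rho\log|\varphi'|=\log|\varphi'(0)|\le\log R$. Hence the non-negative function
$$
Y=\log\frac{3d}{\eps(1-\rho)}
$$
on the circle $|\zeta|=\rho$ has mean at most $\log(6R/\eps)\le2L$. Where $d>\eps$, we have $Y>8L$. Therefore $\PP_\rho(d>\eps)\le1/4$.

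\medskip

{\em Step 3.} The function $\tau(K)+\log2R-G_K\circ\varphi$ is non-negative and harmonic. Its value at the origin is at most $\log2R$, because $\dist(w,K)\ge1$. By (\ref{eq:green}), it is at least $\tau(K)$ wherever $\dist(\varphi,K)\le\eps$. Consequently,
$$
\PP_\rho\bigl(\dist(\varphi,K)\le\eps\bigr)\le\frac{\log2R}{40t}\le\frac14.
$$
Together with Step 2, this shows that $\PP_\rho(|\varphi|\ge R-\eps)\ge1/2$. For $a\in K$, the function $\log|\varphi-a|$ is harmonic, so
$$
\E_\rho\log^+\frac1{|\varphi-a|}=\E_\rho\log^+|\varphi-a|-\log|w-a|\ge\frac12\log\frac R2-\log(4e^{2t})\ge t.\qedhere
$$
\end{proof}

\subsection{Shadowing with polynomial degree}

We now build the expensive block. On most small arcs of the circle, it follows one of the maps from Lemma \ref{covering}, run at high frequency.

\begin{lemma}
\label{expensive-block}
Every state $(g,r,t,D)$ with $D=t$ has a successor $h$ of degree at most $e^{50L}$ with the following property. If $f$ is entire and $|f-h|\le e^{-10L}$ on $\{|z|=r'\}$, then $f$ satisfies $m(r',a)\ge t/3$ for all $a\in K$.
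\end{lemma}

\begin{proof}
After rescaling, $r'=1$. Put $X=e^L$ and $\eta=X^{-10}$, and note that $R\le X$. On the unit circle, the polynomial $g_1=g+2e^{2t}z^{60t}$ satisfies $e^{2t}\le|g_1|\le3e^{2t}$. By Bernstein's inequality, $|g_1'|\le180te^{2t}\le X$ there.

Divide the circle into $M=\lceil2\pi X^{11}\rceil$ equal arcs $I_j$, and let $w_j$ be the value of $g_1$ at the midpoint of $I_j$. Then $|g_1-w_j|\le\eta$ on $I_j$. Let $\varphi_j$ be the map given by Lemma \ref{covering} for $w_j$, and let $p_j$ be the Taylor polynomial of $\varphi_j(\rho\zeta)-w_j$ of degree $n=\lceil X^9\rceil$. For $|\zeta|\le1$, the remainder is at most $R\rho^n/(1-\rho)\le\eta$. In particular, $|p_j|\le3R$.

Let $\chi_j$ be the Fej\'er mean of order $q=\lceil X^{24}\rceil$ of the indicator function of $I_j$, regarded as a Laurent polynomial. On the circle, $\chi_j\ge0$ and $\sum\chi_j=1$. The Fej\'er kernel is bounded by $\pi^2/((q+1)u^2)$ for $|u|\le\pi$. Hence $1-\chi_j\le2M/q\le2X^{-12}$ on the middle half $I_j'$ of $I_j$. With $N=2Mq$, define
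$$
h(z)=g_1(z)+\sum_j\chi_j(z)\,p_j(z^N).
$$
As $p_j(0)=0$, the sum involves only powers of $z$ between $N-q$ and $nN+q\le X^{50}$. Moreover, $|h|\le3e^{2t}+3R$ on the circle. So $h$ is a successor of the required degree. Adding up the three errors, we find
$$
|h(z)-\varphi_j(\rho z^N)|\le\eta+\eta+12RX^{-12}\le3\eta,\qquad z\in I_j'.
$$

Let $a\in K$. Since $4\eta\le X^{-9}/3$, the first assertion of Lemma \ref{covering} gives $|f(z)-a|\le2|\varphi_j(\rho z^N)-a|$ on $I_j'$. As $z$ runs through $I_j'$, the point $z^N$ goes around the circle exactly $q$ times. The arcs $I_j'$ have total measure $1/2$, so the second assertion gives $m(1,a)\ge(t-\log2)/2\ge t/3$.
\end{proof}

\section{Condition (iii) is sufficient}

In this section, we prove that (iii) implies (ii) in Theorem \ref{main-thm}. That (ii) implies (i) is clear.

\begin{proof}[Proof that {\em (iii)} implies {\em (ii)}]
{\em Step 1.} Let $\Lambda=10^5$ and $t_n=\Lambda^n$. Split the index of each Hyllengren set into residue classes modulo $q$, where $2^q\ge\Lambda^2$. This shows that the given Hyllengren sets are covered by countably many sets
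$$
H_s=\limsup_{n\text{ even}}B(a_{s,n},e^{-t_n}),\qquad s=1,2,\dots.
$$
Replacing the centres with $|a_{s,n}|>t_n$ by $0$ removes no point from $H_s$. For odd $n$, we put $a_{s,n}=0$.

Let $\limsup K_k$ be the given tower set, and let $n_k$ be the largest odd integer with $t_{n_k}\le e^{L_{k-1}/2}$. We keep only those discs of $K_k$ whose centres lie in $B(0,t_{n_k}-1)$, or use $B(0,\eps_k)$ if there are none. Enlarge these discs to radius $2\eps_k^{1/1000}=e^{-L_k'}$ and call their union $K_k'$. Then $\limsup K_k\subset\limsup K_k'$. By (\ref{eq:tower2}) and Lemma \ref{thickening}, for all $k$ from some large $k_0$ on,
$$
K_k'\subset B(0,t_{n_k}),\qquad\tau(K_k')\ge\frac{e^{L_{k-1}}}{1000}-\log6t_{n_k}\ge40t_{n_k}.
$$

{\em Step 2.} We define states $(g_n,r_n,t_n,D_n)$ for $n\ge n_{k_0}$, starting from $g(z)=z$, $r=1$ and $D=t$. If $n$ is not one of the $n_k$, let $g_{n+1}$ be the successor given by Lemma \ref{cheap-block} for the points $a_{s,n}$, and put
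$$
r_{n+1}=r_n',\qquad D_{n+1}=\max(300D_n,t_{n+1}).
$$
If $n=n_k$, then $D_n=t_n$, as we check in Step 3. In this case, let $g_{n+1}$ be the successor given by Lemma \ref{expensive-block} for $K_k'$, and put
$$
r_{n+1}=r_n'\exp\bigl(t_ne^{-50L_k'}\bigr),\qquad D_{n+1}=e^{100L_k'}.
$$
In both cases $|g_{n+1}|\le e^{56t_n}$ on $B(0,r_{n+1})$, so we obtain a new state. The sequences $r_n$ and $D_n$ are increasing.

\medskip

{\em Step 3.} We have $D_{n_k+1}\le e^{L_k/10}$ and $300/\Lambda\le\Lambda^{-1/2}$. By induction on $n$,
$$
D_n/t_n\le\max\bigl(1,\ e^{L_k/10}\,t_n^{-1/2}\bigr),\qquad n_k<n\le n_{k+1}.
$$
If $k_0$ is large, then $t_{n_{k+1}}>\Lambda^{-2}e^{L_k/2}\ge e^{L_k/5}$. Hence $D_n=t_n$ for $n=n_{k+1}$, as required. In particular, $r_n'=er_n$ for infinitely many $n$, and $r_n\to\infty$.

\medskip

{\em Step 4.} By (\ref{eq:successor}), the polynomials $g_n$ converge to an entire function $f$ with $f'(0)=1$. Moreover,
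\begin{equation}
\label{eq:limit}
|f(z)-g_{n+1}(z)|\le e^{-t_n}(|z|/r_{n+1})^{D_{n+1}},\qquad|z|\le r_{n+1}.
\end{equation}
Thus $T(r)\le\Lambda t_n+1$ for $r\le r_{n+1}$.

Suppose $a\in B(a_{s,n},e^{-t_n})$ for a large even $n$. By Lemma \ref{cheap-block} and (\ref{eq:limit}), we have $|f-a|\le3e^{-c_st_n}$ on a set of measure at least $c_s$ of a circle with radius in $[r_n,r_{n+1}]$. It follows that $\Delta(a,f)\ge c_s^2/\Lambda$ for $a\in H_s$.

Suppose now that $a\in K_k'$ and $n=n_k$. On the circle $|z|=r_n'$, the right side of (\ref{eq:limit}) is at most $\exp(-e^{50L_k'})\le e^{-10L_k'}$. Lemma \ref{expensive-block} gives $m(r_n',a)\ge t_n/3$. So $\Delta(a,f)\ge1/(3\Lambda)$ on the tower set.
\end{proof}

\section{Condition (iii) is necessary}

In this section, $f$ is a non-constant meromorphic function, and we cover $V(f)$ as in Theorem \ref{main-thm}(iii). Constants $C$ depend only on $f$.

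For large $j$, choose $r_j$ with $T(r_j)=2^j$. As $r_j\to\infty$, there are infinitely many $J$ with $r_{J+1}\ge r_J\exp(J^{-2})$. Among these, pick $J_1<J_2<\cdots$, with $J_1$ large and so sparse that
$$
\eps_k=2^{-J_k/2}\qquad\text{satisfies}\qquad\eps_{k+1}\le\exp(-1/\eps_k).
$$
Write $R_k=r_{J_k}$. Let $A(r)$ be the set of $a$ with $|a|\le T(r)$ and $|a-f(0)|\ge1/T(r)$, where the second condition is void if $f(0)=\infty$.

The following lemma is the usual proof of the second main theorem \cite[Chapter 2]{hayman-book}, arranged so that the error is only logarithmic in the number of values.

\begin{lemma}
\label{smt}
Let $R_1\le r\le R_k$ and $L\ge J_k$. If the points $a_1,\dots,a_q\in A(r)$ have mutual distances at least $2e^{-L}$, then
$$
\sum_{i=1}^q\E_r\log^+\frac{e^{-L}}{|f-a_i|}\le2T(r)+5L+2\log q.
$$
\end{lemma}

\begin{proof}
Write $J=J_k$, $R=r\exp(J^{-2})$ and $\rho=(r+R)/2$. Let $F$ be $f$ or one of the $f-a_i$. Since $T(R)\le2^{J+1}$ and $a_i\in A(r)$, we have $T(R,F)+T(R,1/F)\le C2^J$. Hence $F$ has at most $CJ^22^J$ zeros and poles $c$ with $|c|<\rho$. Differentiating the Poisson--Jensen formula, we get for $|z|=r$,
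$$
\Bigl|\frac{F'(z)}{F(z)}\Bigr|\le\frac{2\rho}{(\rho-r)^2}\,\E_\rho\bigl|\log|F|\bigr|+\sum_c\frac2{|z-c|}.
$$
We take square roots term by term and use $\E_r|z-c|^{-1/2}\le C$. This gives
$$
\E_r|F'/F|^{1/2}\le CJ^22^J\le Ce^J.
$$

The sets $\{|f-a_i|<e^{-L}\}$ are disjoint, so
$$
\sum_i\log^+\frac{e^{-L}}{|f-a_i|}\le\log^+\frac1{|f'|}+2\log\Bigl(1+\sum_i\Bigl|\frac{f'}{f-a_i}\Bigr|^{1/2}\Bigr).
$$
By concavity of the logarithm, the last term has mean at most $2\log q+2J+C$. In the same way, $\E_r\log^+|f'/f|\le2J+C$. The first term on the right therefore has mean at most $T(r,f')+C\le2T(r)+2J+C$. Since $J_1$ is large, the lemma follows.
\end{proof}

\begin{proof}[Proof that {\em (i)} implies {\em (iii)}]
{\em Step 1.} For each integer $s\ge1$, let $\mathcal R_s$ consist of one radius with $T(r)=(1+1/s)^i$ for each large $i$. Set
$$
F(r,s)=\{a\in A(r):m(r,a)\ge T(r)/s\}.
$$
Suppose $r\le\tilde r$, where $r\in\mathcal R_s$ and $\tilde r$ does not exceed the next element of $\mathcal R_s$. The first main theorem and the monotonicity of $N(r,a)$ give $m(r,a)\ge m(\tilde r,a)-T(r)/s-O(1)$. Hence every $a\ne f(0)$ with $\Delta(a,f)>2/s$ lies in $F(r,s)$ for infinitely many $r\in\mathcal R_s$. The single value $f(0)$, if finite, is covered by a Hyllengren set.

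\medskip

{\em Step 2.} Let $r\in\mathcal R_s\cap(R_{k-1},R_k]$, where $k$ is large and $s\le k$. Then $T=T(r)\ge2^{J_{k-1}}\ge8s$. Put
$$
L=\max\bigl(J_k,\ T/2s\bigr),\qquad\ell_L(x)=\min\bigl(L,\ \log^+(1/|x|)\bigr).
$$
We have $\log^+(1/|x|)=\ell_L(x)+\log^+(e^{-L}/|x|)$. Let $F'$ be the set of $a\in F(r,s)$ with $\E_r\log^+(e^{-L}/|f-a|)\ge T/2s$. Then
\begin{equation}
\label{eq:rest}
\E_r\,\ell_L(f-a)>T/2s,\qquad a\in F(r,s)\setminus F'.
\end{equation}
If $q$ points of $F'$ are $2e^{-L}$-separated, Lemma \ref{smt} gives $qT/2s\le2T+5L+2\log q$. Since $2\log q\le qT/4s$ and $T\le2sL$, this forces $q\le36s^2L/T$. Taking a maximal separated set, we cover $F'$ by at most $36s^2L/T$ discs $B(a_i,2e^{-L})$.

\medskip

{\em Step 3.} Say that $(r,s)$ is of the {\em first kind} if $L=T/2s$. In this case (\ref{eq:rest}) is impossible, as $\ell_L\le L$. So $F(r,s)$ is covered by $18s$ discs of radius $2\exp(-(1+1/s)^i/2s)$. If we write $i=2sj+l$ with $0\le l<2s$, this radius is at most $\exp(-2^j)$ for large $j$. For fixed $s$, the points lying in infinitely many sets $F(r,s)$ of the first kind are therefore covered by $36s^2$ Hyllengren sets.

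\medskip

{\em Step 4.} For the remaining pairs, $L=J_k$. Let $\mu_r$ be the distribution of $f$ on $\{|z|=r\}$, and put
$$
\sigma_{r,s}=\frac{2s}T\,\mu_r+\frac2L\sum_i\delta_{a_i}.
$$
This measure has mass at most $74s^2/T$. By Step 2, $\int\ell_L(a-x)\,d\sigma_{r,s}(x)\ge1$ for all $a\in F(r,s)$.

Let $Z_k$ be the union of the sets $F(r,s)$, and $\sigma_k$ the sum of the measures $\sigma_{r,s}$, over all remaining pairs with $s\le k$ and $R_{k-1}<r\le R_k$. Summing a geometric series for each $s$, we get
$$
\|\sigma_k\|\le148k^4\,2^{-J_{k-1}}.
$$
Let $K_k$ be an $\eps_k$-set which covers $Z_k\cap B(0,k)$ and has its centres in this set. If the set is empty, we take a single disc, for which $\tau(K_k)\ge1/\eps_{k-1}$ by the choice of $J_k$.

Otherwise, write $\eps_k=e^{-\beta J_k}$ with $\beta=(\log2)/2>1/3$. If $|y-a|\le\eps_k$, then
$$
\log^+\frac1{|y-x|}\ge\ell_{\beta J_k}(a-x)-\log2\ge\beta\,\ell_{J_k}(a-x)-\log2.
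$$
So for large $k$, we have $\int\log^+(1/|y-x|)\,d\sigma_k(x)\ge1/4$ for all $y\in K_k$. On the other hand, $K_k\subset B(0,k+1)$, so its equilibrium measure $\omega$ satisfies
$$
\int\log^+\frac1{|y-x|}\,d\omega(y)\le\tau(K_k)+\log(2k+3),\qquad x\in\C.
$$
By Fubini's theorem and the bound $J_{k-1}\ge k-1$,
$$
\tau(K_k)\ge\frac1{4\|\sigma_k\|}-\log(2k+3)\ge2^{J_{k-1}/2}=\frac1{\eps_{k-1}}
$$
for all large $k$. Thus $\limsup K_k$ is a tower set. By Step 1, it contains every point of $V(f)\setminus\{f(0)\}$ not covered in Step 3.
\end{proof}

\section{Zero capacity is not enough}

In this section, we deduce Corollary \ref{liouville}. Let $O_n$ be the union of the open intervals of half-length $\exp(-4^n)$ centred at the points $p2^{-n}$, $0\le p\le2^n$. Then $E=\limsup O_n$ is a $G_\delta$ set.

\begin{proof}[Proof of Corollary \ref{liouville}]
{\em Step 1.} Let $n_1=2$ and $n_{k+1}=8^{n_k}$. Cover $\bigcup_{n_k\le n<n_{k+1}}O_n$ by finitely many discs of radius $\eps_k=\exp(-4^{n_{k+1}})$ centred in this set, and call their union $K_k$. It lies in the union of the discs $B(p2^{-n},2\exp(-4^n))$ with $n\ge n_k$. By subadditivity,
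$$
\frac1{\tau(K_k)+\log2}\le\sum_{n\ge n_k}\frac{2^n+1}{4^n}\le4\cdot2^{-n_k}.
$$
Hence $\tau(K_{k+2})\ge1/\eps_k$. The even and the odd $k$ therefore give two tower sets, which together cover $E$. By Theorem \ref{main-thm}, $E\subset V(f_1)\cup V(f_2)$ with $f_1,f_2$ entire. In particular, $E$ is polar.

\medskip

{\em Step 2.} Now let $\limsup K_k$ be an arbitrary tower set, and let $\limsup_jB(a_{s,j},\exp(-2^j))$, $s\ge1$, be Hyllengren sets. By Theorem \ref{main-thm}, it suffices to find a point of $E$ outside all of them. Starting from $I_{k_0}=[0,1]$ with $k_0$ large, we construct nested closed intervals $I_k$ with
$$
|I_k|\ge\exp(-e^{L_k/2}).
$$

Given $I_k$, put $\delta=\eps_{k+1}^{1/8}$. Let $\mathcal D_k$ be the family of discs $B(a_{s,j},\exp(-2^j))$ with $s\le j$ and $L_k<j\le L_{k+1}$. We apply Lemma \ref{thickening}, with $R=3$, to the discs of $K_{k+1}$ that come within $\delta$ of $[0,1]$. It shows that the points of $I_k$ within $\delta$ of $K_{k+1}$ form a set of length at most $72\exp(-e^{L_k}/8)$. The points within $\delta$ of a disc of $\mathcal D_k$ or of an endpoint of $I_k$ form a set of length at most
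$$
\sum_{j>L_k}2j\exp(-2^j)+2(L_{k+1}^2+1)\delta.
$$
By (\ref{eq:tower2}), both bounds are $o(|I_k|)$. So some interval $[x-\delta,x+\delta]\subset I_k$ misses $K_{k+1}$ and all discs of $\mathcal D_k$.

Choose $n$ with $\delta/4<2^{-n}\le\delta/2$. Let $I_{k+1}$ be the closed interval of length $\exp(-4^n)$ centred at a point $p2^{-n}$ nearest to $x$. Then $I_{k+1}\subset O_n\cap[x-\delta,x+\delta]$. It is long enough, since $4^n<16e^{L_{k+1}/4}\le e^{L_{k+1}/2}$.

The point common to all the $I_k$ lies in $E$. It belongs to no $K_k$ with $k>k_0$, and for each $s$, to only finitely many of the discs $B(a_{s,j},\exp(-2^j))$.
\end{proof}

\section{The exponent $1/2$ is sharp}

In this section, we prove Theorem \ref{error-thm}.

\begin{proof}[Proof of Theorem \ref{error-thm}{\em (i)}]
Fix $\eps>0$, and choose radii $r_j$ so that $t_j=T(r_j)\ge1$ satisfies $t_{j+1}=t_j+\eps\psi(t_j)$. As $\psi(t)/t$ is non-increasing, the ratios $\psi(t_{j+1})/\psi(t_j)$ are bounded. Hence $\sum1/\psi(t_j)\le C\int\psi^{-2}<\infty$.

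Let $\omega$ be the equilibrium measure of any non-polar compact set. By Fubini's theorem and the boundedness of its potential from below, $\int m(r,a)\,d\omega(a)$ is bounded in $r$. So $\sum m(r_j,a)/\psi(t_j)<\infty$ for $\omega$-a.e.~$a$. The Borel set where this series diverges thus contains no non-polar compact set, and is polar. For $r_j\le r\le r_{j+1}$, the first main theorem gives
$$
m(r,a)\le m(r_j,a)+\eps\psi(t_j)+O(1).
$$
Since $\psi\to\infty$, we get $\limsup m(r,a)/\psi(T(r))\le\eps$ outside a polar set. It remains to let $\eps\to0$ along a sequence.
\end{proof}

For part (ii), the degree plays no role. What matters is that one block raises the characteristic only by about the amount that it adds to the proximity function.

\begin{lemma}
\label{hop}
Let $g$ be entire, $r>0$, $|a|\le1/2$, $\tau\ge3$ and $\eta>0$. There are entire functions $h_N$, tending to $g$ locally uniformly in $\{|z|<r\}$ as $N\to\infty$, such that $h_N-g$ vanishes to order at least $N$ at the origin and
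$$
T(r,h_N)\le T(r,g)+2\tau,\qquad\PP_r\bigl(|h_N-a|\le e^{-\tau}|g-a|\bigr)\ge1-\eta.
$$
\end{lemma}

\begin{proof}
Let $p$ be the polynomial with $p(0)=0$ and $\operatorname{Re}p=(\tau+1)(\mathcal K_n-1)$ on the unit circle, where $\mathcal K_n$ is the Fej\'er kernel. If $n$ is large, then $\PP_1(\operatorname{Re}p\le-\tau)\ge1-\eta$. Also, $\E_1(\operatorname{Re}p)^+=\E_1(\operatorname{Re}p)^-\le\tau+1$. Put
$$
h_N(z)=a+(g(z)-a)\exp p\bigl((z/r)^N\bigr).
$$
Then $\log^+|h_N|\le\log^+|g|+(\operatorname{Re}p)^++\log2$, and all the assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{error-thm}{\em (ii)}]
The divergence of the integral implies that $\psi(t)/t\to0$. We construct an entire function and probability measures $\mu_k$ on $B(0,1/2)$ in stages. We start from $g(z)=z$, the uniform measure $\mu_0$ on $\{|x|=1/4\}$, and $\delta_0=1/4$.

Lemma \ref{hop} will be applied on an increasing sequence of circles. The inequalities that we record are strict, and survive small uniform perturbations on the circle in question. Each time, we take $N\ge2$ so large that the new function is extremely close to the old one on the disc bounded by the previous circle. In this way the functions converge to an entire function $f$ with $f'(0)=1$, for which all the recorded inequalities hold.

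\medskip

{\em Step 1.} At stage $k$, first increase the radius by $1$, and apply Lemma \ref{hop} with $a=0$ and $\tau$ very large. The resulting function $g$ satisfies $\PP_r(|g|<1)>1/2$.

Choose $A\ge k+3$ with $e^{-A}\le2^{-k}\delta_{k-1}$. Then choose $t_0>\max(1,T(r,g))$ so that $A\psi(t)\le t/2$ for $t\ge t_0$. Define
$$
\tau_i=A\psi(t_{i-1}),\qquad t_i=t_{i-1}+2\tau_i\le2t_{i-1}.
$$
Since $\psi$ is non-decreasing,
$$
\sum_i\frac1{\tau_i}=\sum_i\frac{t_i-t_{i-1}}{2A^2\psi(t_{i-1})^2}\ge\frac1{2A^2}\int_{t_0}^\infty\frac{dt}{\psi(t)^2}=\infty.
$$
Take $n$ with $\sum_{i\le n}1/\tau_i\ge2^k$. Lemma \ref{redistribution}, applied to $\mu_{k-1}$, gives points $a_1,\dots,a_n$ and a measure $\mu_k$ with $I(\mu_k)\le I(\mu_{k-1})+2^{1-k}$. Put $\delta_k=\min_{i\le n}e^{-\tau_i}$. Each point of $\supp\mu_k$ is within $2^{-k-1}\delta_{k-1}$ of $\supp\mu_{k-1}$, so all the supports stay in $B(0,1/2)$.

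\medskip

{\em Step 2.} For $i=1,\dots,n$ in turn, suppose that the current function satisfies
$$
T(r,g)<t_{i-1},\qquad\PP_r(|g|<1)>1/2
$$
on the current circle. The same holds for a slightly larger radius $r_i$. We apply Lemma \ref{hop} there, with $a_i$, $\tau_i$ and a small enough $\eta$. The new function satisfies
\begin{equation}
\label{eq:recorded}
T(r_i,h)<t_i,\qquad\PP_{r_i}\bigl(|h-a_i|<2e^{-\tau_i}\bigr)>1/2.
\end{equation}
We record these inequalities. They imply the hypothesis for the next value of $i$, so the stage can be completed.

\medskip

{\em Step 3.} Let $\mu$ be a weak limit point of the measures $\mu_k$, and $F=\supp\mu$. By lower semicontinuity, $I(\mu)<\infty$, so $F$ has positive capacity. Every point $a\in F$ is within $\delta_k/2$ of $\supp\mu_k$, and hence lies in one of the discs $B(a_i,e^{-\tau_i})$ of stage $k$. By (\ref{eq:recorded}) for $f$,
$$
m(r_i,a)\ge\frac{\tau_i-\log3}2\ge\frac A4\,\psi(t_{i-1})\ge\frac A8\,\psi(t_i)\ge\frac k8\,\psi(T(r_i))
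$$
when $k$ is large. Letting $k\to\infty$ finishes the proof.
\end{proof}

\end{document}
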